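# Dihedral coverings of $n$-gonal curves in ruled surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the dihedral Galois coverings of a curve in a ruled surface in terms of its degree over the base and the gonality $d$ of the base. To do so, we prove that an abelian variety of dimension $g$ without constant part over the function field of the base has at most $(150d)^{2g}$ rational torsion points.

## 1. Introduction

### 1.1. Motivation

For an abelian group $\mathcal Q$, let $\mathbb D(\mathcal Q)=\mathcal Q\rtimes\mathbb Z_2$, with $\mathbb Z_2$ acting by $-1$. Degtyarev [D1] proved that only finitely many groups $\mathbb D(\mathcal Q)$ are uniform quotients of the fundamental groups of nontrivial trigonal curves in Hirzebruch surfaces. The groups $\mathcal Q$ are the torsion groups of elliptic curves over $\mathbb C(t)$, found in [CP]. (The list in the first arXiv version of [D1] should also contain $\mathbb Z_{12}$, since $X_1(12)$ is rational.) The sequels [D2], [D3], [Ü] treat metabelian quotients. They keep the curve trigonal and the base rational, as they rely on genus zero subgroups of the modular group.

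Removing these restrictions leads to the torsion of an abelian variety of dimension $g$ over the function field of a curve of gonality $d$. For $g=1$, Abramovich's theorem [A] gives a bound polynomial in $d$. Bakker and Tsimerman [BT] treated varieties with real multiplication. In general, a bound depending only on $g$ and $d$ is due to Looper and Yap [LY]. Gao and Gu [GG] obtained the explicit bound
$$e^{7200g^3d^3}\cdot 2^{2^{2^{32gd+6}}}$$
and announced that the second factor can be made doubly exponential. Huang [H], complementing [GG], obtained a bound polynomial in the *genus* of the base. To our knowledge, no bound polynomial in the gonality was known for arbitrary abelian varieties of any dimension $g\ge2$. We prove one, with an absolute constant.

### 1.2. Principal results

Let $B$ be a smooth projective complex curve of gonality $d$, and put
$$c(1)=30,\qquad c(d)=150d\quad(d\ge2).$$
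Let $\Sigma\to B$ be a geometrically ruled surface with a section $E$. An *$n$-gonal curve* is a reduced curve $C\subset\Sigma$ of degree $n$ over $B$ that contains neither $E$ nor a fiber.

Remove from $\Sigma$ the curve $C\cup E$ and finitely many fibers. A *$\mathbb D(\mathcal Q)$-covering* of $C$ is a homomorphism from the fundamental group of what remains to $\mathbb D(\mathcal Q)$ which is onto already on a general fiber. If $B=\mathbb P^1$, every dihedral quotient of the affine group considered in [D1] has this property, by the Zariski–van Kampen theorem.

A general fiber has $n+1$ punctures. An even number of their meridians, say $2g+2$, are sent to *reflections*, *i.e.*, to elements outside $\mathcal Q$. Let $\mathcal R\subset\mathcal Q$ be generated by the images of the other meridians. Let $Y$ be a smooth projective model of the double covering defined by $\mathbb D(\mathcal Q)\to\mathbb Z_2$, and let $q=h^{1,0}(Y)-h^{1,0}(B)$.

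**Theorem 1.2.1.** *For any $\mathbb D(\mathcal Q)$-covering of an $n$-gonal curve, $\mathcal Q/\mathcal R$ is a quotient of a group $\mathbb Z^{2q}\oplus T$ with*
$$|T|\le c(d)^{2(g-q)}\le c(d)^{n-1}.$$

The covering is *uniform* if all meridians of $C$ go to reflections. Then $\mathcal R=0$ if $n$ is odd, and $\mathcal R$ is cyclic if $n$ is even. The setting of [D1] is that of uniform coverings with $n=3$, $d=1$, $q=0$. In that case the list of [D1] is more precise than our bound.

**Corollary 1.2.2.** *If $n$ is odd and an irreducible $n$-gonal curve has a $\mathbb D(\mathcal Q)$-covering, then $|\mathcal Q|\le c(d)^{n-1}$. In particular, $|\mathcal Q|\le30^{n-1}$ for every dihedral quotient of $\pi_1(\mathbb P^2\smallsetminus C)$, where $C$ is irreducible and has a point of multiplicity $\deg C-n$.*

The underlying estimate is not specific to hyperelliptic Jacobians.

**Theorem 1.2.3.** *Let $A$ be an abelian variety of dimension $g$ over $\mathbb C(B)$ with trivial $\mathbb C(B)/\mathbb C$-trace. Then*
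$$|A(\mathbb C(B))_{\rm tors}|\le c(d)^{2g}.$$

For all $g$ and $d$, there are examples over a base of gonality at most $d$ with at least $\max(5,d^{1/3})^{2g}$ torsion points, see Subsection 5.3. Thus, the logarithm of the best possible bound is $g\log(2d)$ up to absolute constant factors. We do not determine the exact exponent of $d$, which lies between $2g/3$ and $2g$.

### 1.3. Contents of the paper

In Section 2, we estimate the Gram determinant of the Gaussians placed at the points of a lattice. In Section 3, this determinant is used as a potential on the base of a family of abelian varieties. Section 4 contains the main estimate. Given a map $B\to\mathbb P^1$, we glue along their torsion the abelian varieties over any two points with the same image. When the two points collide, the potential has a deep pole, unless the family nearly descends to $\mathbb P^1$ there. In the latter case, the Arakelov inequality improves by a matching amount. The statements above are deduced in Section 5.

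The comparison of local contributions with the Arakelov inequality goes back to Hindry and Silverman [HS]. It is also the strategy of [LY], where determinantal Green functions are used, and of [GG]. Bounding gonality by means of the diagonal of $B\times B$ is an idea of Hwang and To [HT].

## 2. Gaussian determinants

In this section, $V$ is a real vector space with a symplectic form $\Omega$ and a compatible complex structure $J$, so that $|x|^2=\Omega(x,Jx)$ is a Hermitian norm. We attach an invariant $\varphi$ to each discrete subgroup, bound it from above, and find when it is finite.

### 2.1. The invariant $\varphi$

In a symplectic basis, $J$ is given by a period matrix $\tau$, and a vector is $x=p+\tau q$ with $p,q\in\mathbb R^g$. Consider the unit vectors
$$k_x(\xi)=\det(2\operatorname{Im}\tau)^{1/4}\exp\bigl(\pi i\,{}^t(\xi+q)\tau(\xi+q)+2\pi i\,p\cdot\xi+\pi i\,p\cdot q\bigr)\tag{2.1.1}$$
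in $L^2(\mathbb R^g)$. Their Gram matrix is
$$G(x,y)=\int\bar k_xk_y=\exp\bigl(-\tfrac\pi2|x-y|^2+\pi i\,\Omega(x,y)\bigr).$$
For a discrete subgroup $M\subset V$, let $\operatorname{vol}M$ be its covolume in its real span, and put
$$\varphi(M)=\inf_S\frac1{|S|}\log\det G_S\in[-\infty,0].$$
Here $S$ runs over the nonempty finite subsets of $M$, and $G_S=G|_{S\times S}$.

**Lemma 2.1.2.** *The infimum is the decreasing limit along the cubes $\{1,\dots,2^k\}^{\operatorname{rk}M}$, in any basis of $M$. One has $\varphi(M)\le\varphi(M')$ for $M'\subset M$, and $\varphi(M)\le\varphi(tM)$ for real $t\ge1$.*

*Proof.* Order $M$ lexicographically, and let $\delta$ be the distance from $k_0$ to the span of all $k_y$ with $y<0$. The determinant $\det G_S$ is the product, over $x\in S$, of the squared distances from $k_x$ to the span of its predecessors in $S$. Translations are induced, up to phases, by unitary operators. Hence, each factor lies in $[\delta^2,1]$. In a large cube, all but a small fraction of the factors are close to $\delta^2$. So the infimum and the limit both equal $\log\delta^2$. The sequence decreases by Fischer's inequality.

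The inequality for $M'$ is obvious. Replacing $M$ with $tM$ multiplies $G$ entrywise by a positive semidefinite matrix with unit diagonal. By Oppenheim's inequality, this does not decrease the determinants. ∎

### 2.2. An upper bound

Write $V_{\mathbb C}=\bar F\oplus F$ for the eigenspace decomposition of $J$, and $x=x'+x''$ accordingly. For a real subspace $K\subset V$, let $\lambda_1\ge\dots\ge\lambda_{\dim K}$ be the eigenvalues of the form $|x'|^2$ on $K_{\mathbb C}$ relative to $|x|^2$. They lie in $[0,1]$ and are symmetric under $\lambda\mapsto1-\lambda$. The multiplicity of $0$ is $\frac12\dim(K\cap JK)$.

For $0<s<1$ and a lattice $M$ spanning $K$, put
$$\eta_s(\lambda)=\frac{\lambda-(1-\lambda)}{\lambda^s-(1-\lambda)^s},\qquad
\Theta_s(K)=\frac12\sum_l\log\eta_s(\lambda_l),$$
$$Z_s(M)=(1-s)\log\operatorname{vol}M+\Theta_s(K).$$
One has $\eta_s(0)=\eta_s(1)=1$, and $\eta_s\le2^{s-1}/s$ by the convexity of $x^{s-1}$.

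Let $\Lambda\subset V$ be a lattice of full rank for which $K$ is rational. Denote by $\Lambda^*$ and $K^\Omega$ the dual lattice and the annihilator with respect to $\Omega$. Then
$$\operatorname{vol}(\Lambda^*\cap K^\Omega)=\frac{\operatorname{vol}(\Lambda\cap K)}{\operatorname{vol}\Lambda},\qquad \Theta_s(K^\Omega)=\Theta_s(K).\tag{2.2.1}$$
The first formula is standard. For the second, note that $K^\Omega=JK^\perp$. The eigenvalues in $(0,1)$ of the compressions of a projection to a subspace and to its orthogonal complement correspond under $\lambda\mapsto1-\lambda$.

**Proposition 2.2.2.** *One has $s\,\varphi(M)\le Z_s(M)$.*

*Proof.* The bounded operator $G$ on $\ell^2(M)$ commutes with the translations twisted by $e^{\pi i\Omega}$. Such operators form a von Neumann algebra with trace $\operatorname{Tr}P=P(0,0)$. Along large cubes, $|S|^{-1}\operatorname{tr}G_S^s\to\operatorname{Tr}G^s$, as one sees by approximating $x^s$ with polynomials. By the inequality of arithmetic and geometric means, it suffices to prove that $\log\operatorname{Tr}G^s\le Z_s(M)$.

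Replacing $M$ with $M\oplus M$ doubles both sides. So we may assume that $K$ is an orthogonal sum of planes, with $\Omega$ equal to $c_j\in[0,1]$ times the area form on the $j$-th one. The eigenvalues $\lambda_l$ are then $(1\pm c_j)/2$. Both sides are continuous in the $c_j$, so assume that all $c_j>0$.

On one plane, put $w=(1-c)/(1+c)$. The generating function of the Laguerre polynomials $L_n$ gives
$$G=\sum_{n\ge0}(1-w)w^n\,c^{-1}P_n,\qquad
P_n(x,y)=c\,L_n(\pi c|x-y|^2)\,e^{-\pi c|x-y|^2/2+\pi i\Omega(x,y)}.$$
Here $P_n$ is the kernel of an orthogonal projection in $L^2(\mathbb R^2)$, namely the projection to the $n$-th Landau level. Multiplying over all planes, we obtain $G=\sum p_{\mathbf n}G_{\mathbf n}$, where $G_{\mathbf n}$ is the restriction of $P_{\mathbf n}/\prod c_j$ to $M\times M$. Thus $G_{\mathbf n}\ge0$ and $\operatorname{Tr}G_{\mathbf n}=1$.

The operator $G_{\mathbf n}$ factors, equivariantly for the twisted translations, through the image of $P_{\mathbf n}$ in $L^2(K)$. The von Neumann dimension of this image is
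$$\int_{K/M}P_{\mathbf n}(x,x)\,dx=\operatorname{vol}M\prod c_j$$
(*cf.* [R]). This number bounds the trace of the support of $G_{\mathbf n}$. Hölder's inequality gives $\operatorname{Tr}G_{\mathbf n}^s\le(\operatorname{vol}M\prod c_j)^{1-s}$.

Finally, $P\mapsto\operatorname{Tr}P^s$ is subadditive on positive operators [FK]. Therefore,
$$\operatorname{Tr}G^s\le(\operatorname{vol}M)^{1-s}\prod_j\frac{c_j^{1-s}(1-w_j)^s}{1-w_j^s}
=(\operatorname{vol}M)^{1-s}\prod_j\eta_s\Bigl(\frac{1+c_j}2\Bigr).\qquad∎$$

**Lemma 2.2.3.** *Let $0=W_0\subset\dots\subset W_k=V$ be complex subspaces, rational with respect to a lattice containing $M$. Let $M_j$ be the image of $M\cap W_j$ in the Hermitian space $W_j/W_{j-1}$. Then $\sum_jZ_s(M_j)\le Z_s(M)$.*

*Proof.* The function $\log\frac{x-1}{x^s-1}$ has bounded imaginary part in the upper half-plane. The boundary value of this imaginary part is $0$ for $x>0$. At $x=-t<0$ it is $\pi-\arg(t^se^{\pi is}-1)$, which increases from $0$ to $\pi(1-s)$ with $t$. Hence,
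$$\log\frac{x-1}{x^s-1}=\int_0^\infty\log(1+x/t)\,d\mu(t)$$
for a positive measure $\mu$ of mass $1-s$. It follows that
$$Z_s(M)=\frac12\int\log\det(H_t|_M)\,d\mu(t),\qquad H_t(x)=|x'|^2/t+|x''|^2,$$
where the Gram determinant is taken in a basis of $M$.

Each $H_t$ induces the analogous form on the complexification of $W_j/W_{j-1}$. The distance from a vector to the span of $M\cap W_{j-1}$ is at least its distance to $W_{j-1}\otimes\mathbb C$. So $\det(H_t|_M)\ge\prod\det(H_t|_{M_j})$. ∎

### 2.3. Critical subvarieties

Let $l$ be an ample rational class on an abelian variety $X$ of dimension $n\ge1$. We use the following results of Blum and Jonsson [BJ, Theorems C–E, Lemma 2.9, Corollary 2.10]. All valuations $v$ are nontrivial and have finite log discrepancy $A(v)$.

For divisible $m$, a divisor *of $m$-basis type* is $1/m$ times the average of the divisors of a basis of $H^0(ml)$. The maximum $S_m(v)$ of $v$ on such divisors is attained at any basis compatible with the filtration defined by $v$. The limit $S(v)=\lim S_m(v)>0$ exists and depends only on the numerical class of $l$. For each $\epsilon>0$, one has $S_m\le(1+\epsilon)S$ for large $m$, uniformly in $v$. The infimum $\delta=\inf A/S$ is attained, and $\delta^n(l^n)\le(n+1)^n$.

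**Lemma 2.3.1.** *If $(l^n)>(n+1)^n$, there is an effective $\mathbb Q$-divisor $\Delta\equiv c\,l$ with $c<1$ whose non-klt locus is a proper abelian subvariety of $X$.*

*Proof.* We have $\delta<1$. Put $\beta=A-\delta S\ge0$. Any two filtrations have a common compatible basis; the use of such bases is borrowed from [AZ] and [Z]. Rescaling a basis type divisor, we obtain the following.

$(*)$ Given $v,v'$, there is an effective $D\equiv c\,l$, $c<\delta$, such that $A(w)-w(D)>\beta(w)$ for all $w$, with the difference arbitrarily small for $w=v,v'$. In particular, $D$ is klt.

Call an irreducible subvariety $Z\subsetneq X$ *critical* if, for each $\epsilon>0$, some $v$ with center $Z$ satisfies $\beta(v)<\epsilon\,v(I_Z)$. The center of a valuation computing $\delta$ is critical. Translates of critical subvarieties are critical.

Let $Z,Z'$ be critical, and let $Z''$ be a component of $Z\cap Z'$. We claim that $Z''$ is critical. Given $\epsilon$, use $(*)$ to choose $D$ so that the multiplier ideals satisfy
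$$\mathcal J(D,I_Z^\epsilon)\subset I_Z,\qquad \mathcal J(D,I_{Z'}^\epsilon)\subset I_{Z'}.$$
The summation formula [JM, Corollary 2] gives
$$\mathcal J\bigl(D,(I_Z+I_{Z'})^{2\epsilon}\bigr)=\sum_{a+a'=2\epsilon}\mathcal J\bigl(D,I_Z^aI_{Z'}^{a'}\bigr)\subset I_Z+I_{Z'}.$$
So there is a divisorial valuation $w$, with center containing $Z''$, such that
$$0\le\beta(w)<A(w)-w(D)\le2\epsilon\,w(I_Z+I_{Z'}).$$
Its center lies in $Z\cap Z'$ and hence equals $Z''$. At the generic point of $Z''$, the ideal $I_Z+I_{Z'}$ contains a fixed power of $I_{Z''}$. The claim follows.

Take a minimal critical subvariety $Z$, translated to contain $0$. The claim gives $Z=Z-z$ for all $z\in Z$, so $Z$ is an abelian subvariety. Fix $m$ such that $I_Z(ml)$ is globally generated. For small rational $\epsilon$, choose $D$ as above and a general $H\in|I_Z(ml)|$. Then $\Delta=D+\epsilon H$ is not klt along $Z$, and it is klt elsewhere by Bertini's theorem. ∎

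### 2.4. Finiteness of $\varphi$

Interpolation statements like the next one were proposed by Ito [I] and obtained, with larger constants, by Jiang [J]. For tori without subvarieties, see [LW].

**Lemma 2.4.1.** *Assume that $(l^{\dim Z}\cdot Z)>(\dim Z+1)^{\dim Z}$ for every nonzero abelian subvariety $Z\subset X$. If $k$ is sufficiently divisible and $L$ is a general line bundle of class $k^2l$, then $H^0(X,L)\to H^0(X[k],L)$ is onto.*

*Proof.* Take $\Delta$ as in Lemma 2.3.1, with non-klt locus $Z$. The components $Z_i$ of $[k]^{-1}Z$ are translates of $Z$ by points of $X[k]$. The map $\operatorname{Pic}^0X\to\operatorname{Pic}^0Z$ is onto. So, by induction on the dimension, it suffices to show that $H^0(X,L)\to\bigoplus H^0(Z_i,L)$ is onto.

Let $Y_i$ be the part supported on $Z_i$ of the scheme defined by $\mathcal J([k]^*\Delta)$. For every $L$ of class $k^2l$ and every $z\in Z$, Nadel's vanishing theorem shows that
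$$H^0(X,L)\to\bigoplus_iH^0(Y_i+z,L)$$
is onto, and that $L|_{Y_i}$ has no higher cohomology. Let $R_i\subset H^0(Z_i,L)$ be the sum, over $z\in Z$, of the images of $H^0(Y_i+z,L)$. It remains to show that $R_i$ is the whole space.

The surjection $L|_{Y_i}\to L|_{Z_i}$ is nonzero. Since the Fourier–Mukai transform is an equivalence [M], it induces a nonzero map of vector bundles on $\operatorname{Pic}^0X$. Thus $R_i\ne0$ for general $L$.

Suppose that $t_z^*L\cong L$ on $Z_i$. Then $t_z^*L\otimes L^{-1}$ comes from $X/Z$, so the isomorphism extends to a neighborhood of $Z_i$. Hence, $R_i$ is invariant under the theta group of $L|_{Z_i}$. This group acts irreducibly on $H^0(Z_i,L)$. ∎

**Proposition 2.4.2.** *Let $\Lambda\subset V$ be a lattice of full rank on which $\Omega$ is proportional to a rational form. If $\operatorname{vol}(\Lambda\cap W)\ge e^{\dim_{\mathbb C}W}$ for every rational complex subspace $W$, then $\varphi(\Lambda)>-\infty$.*

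*Proof.* One has $e^n>(n+1)^n/n!$. By Lemma 2.1.2, we may shrink $\Lambda$ slightly so that $\Omega$ is rational and Lemma 2.4.1 applies. Choose $k$ there so that $k\Omega$ is even on $\Lambda$.

Then $G$ is invariant under simultaneous translation by $k\Lambda$. The Fourier transform turns it into multiplication by the matrix
$$\hat G(\chi)_{xy}=\sum_{\lambda\in k\Lambda}\chi(\lambda)G(x,y+\lambda),$$
where $\chi$ is a unitary character of $k\Lambda$ and $x,y$ run over representatives of $\Lambda/k\Lambda$. This Poincaré series is the Bergman kernel, evaluated at the $k$-torsion points, of the Appell–Humbert line bundle on $V/k\Lambda$ determined by $\chi$. By Lemma 2.4.1, it is nonsingular for general $\chi$.

Since $\det\hat G$ is real analytic, its logarithm is integrable. So the periodic function $x\mapsto(\log G)(x,x)$ is finite. Jensen's inequality, applied to an eigenbasis of $G_S$, gives $\log\det G_S\ge\sum_{x\in S}(\log G)(x,x)$. ∎

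## 3. Families

We now let the complex structure vary. Dimensions of real subspaces are real, even if the subspaces are $J$-invariant.

### 3.1. The height

A *family* over a smooth algebraic curve $U$ is the local system $\Lambda$ of first homology groups of an abelian scheme over $U$. We equip $V=\Lambda\otimes\mathbb R$ with its complex structures $J_b$ and with a positive real multiple $\Omega$ of a polarization. The subbundle $F\subset V_{\mathbb C}$ is holomorphic.

Let $dd^c=\frac i\pi\partial\bar\partial$. The curvature form of $\det F$ and the *height* of the family are
$$\omega=-\tfrac12dd^c\log\det\operatorname{Im}\tau\ge0,\qquad h=\int_U\omega.$$
The height is finite by the Schwarz lemma. It vanishes if and only if $J$ is locally constant.

The logarithm of the Gram determinant of holomorphically varying vectors is subharmonic. So (2.1.1) and Lemma 2.1.2 give
$$dd^c\varphi(\Lambda)\ge-\omega\tag{3.1.1}$$
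on each component of $U$ where $\varphi(\Lambda)\not\equiv-\infty$.

Near a puncture $v$ of $U$, we write $\sigma$ for a local coordinate and $\ell=\log(1/|\sigma|)$.

**Lemma 3.1.2.** *Let $dd^c\Psi\ge-\eta$ on $U$, where $\eta$ is smooth and integrable. If $\Psi\le(-a_v+o(1))\ell$ near each puncture $v$, then $\sum a_v\le\int\eta$.*

*Proof.* Consider the derivative, with respect to $\log|\sigma|$, of the circular mean of $\Psi$. It is monotone up to an error tending to zero. So it has a limit at $v$, and this limit is at least $a_v$. Apply Green's formula to the complement of small disks about the punctures. ∎

### 3.2. The potential of a family

Call $b\in U$ *generic* if every rational complex subspace of $V_b$ stays complex under parallel transport. All but countably many points are generic. The *slope* of such a subspace $W\ne0$ is
$$\frac{\log\operatorname{vol}(\Lambda\cap W)}{\dim W}.$$
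It is constant under transport, since the covolume is a Pfaffian of $\Omega$. The family is *semistable* if no such $W$ has smaller slope than $V$. In that case $\Lambda^*$ is semistable of the opposite slope, by (2.2.1).

Logarithms of covolumes are submodular. Hence, as in [G], a generic fiber has a canonical filtration $0=W_0\subset W_1\subset\cdots$ whose quotient lattices $\Lambda_j$ are semistable, with slopes $\mu_1<\mu_2<\cdots$. Being canonical, it is a filtration by subfamilies. In particular, a *simple* family, *i.e.*, one without nonzero subfamilies of smaller rank, is semistable.

Define
$$\psi(\Lambda)=\sum_j\bigl(\varphi(e^{1/2-\mu_j}\Lambda_j)+\varphi(e^{1/2+\mu_j}\Lambda_j^*)\bigr)\le0.$$
On subspaces we use the metric $\operatorname{dist}(K,W)=\dim(K+W)-\dim(K\cap W)$.

**Proposition 3.2.1.** *The function $\psi(\Lambda)$ is finite at generic points, and $dd^c\psi(\Lambda)\ge-2\omega$. Let $K$ be a rational subspace of any fiber, and let $k_j=\dim\bigl((K\cap W_j)/(K\cap W_{j-1})\bigr)$. Then, at that fiber,*
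$$s\,\psi(\Lambda)\le Z_s(\Lambda\cap K)+(1-s)\Bigl(\tfrac12\min_i\operatorname{dist}(K,W_i)-\sum_jk_j\mu_j\Bigr).$$

*Proof.* The first assertions follow from Proposition 2.4.2 and (3.1.1).

Let $n_j=\operatorname{rk}\Lambda_j$, and let $M_j\subset\Lambda_j$ be the image of $\Lambda\cap K\cap W_j$. The lattice $e^{-\mu_j}\Lambda_j$ has covolume one. Apply Proposition 2.2.2 either to the rescaled $M_j$ or, using (2.2.1), to its annihilator in the rescaled dual lattice. Since $\varphi\le0$, we find that $s$ times the $j$-th summand of $\psi$ is at most
$$Z_s(M_j)+(1-s)\bigl(\tfrac12\min(k_j,n_j-k_j)-k_j\mu_j\bigr).$$
Now sum, using Lemma 2.2.3 and the identity
$$\operatorname{dist}(K,W_i)=\sum_{j\le i}(n_j-k_j)+\sum_{j>i}k_j.\qquad∎\tag{3.2.2}$$

### 3.3. A neighborhood of a puncture

Let $\dim V=2g$. Write $\sigma=e^{2\pi iz}$ and trivialize $V$ over the half-plane, so that $F_{z+1}=\gamma F_z$, where $\gamma$ is the local monodromy. Estimates refer to $\ell\to\infty$ with $\operatorname{Re}z$ bounded. Put
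$$V^\gamma=\ker(\gamma-1),\qquad I=\operatorname{Im}(\gamma-1)=(V^\gamma)^\Omega,\qquad r=\dim I.$$
We write $\det'$ for the product of the nonzero singular values of a linear map.

We need the following standard facts, see [S]. One has $\gamma=\gamma_0e^\nu$, where $\gamma_0$ has finite order and commutes with $\nu$, and $\nu^2=0$. The subspace $e^{-z\nu}F_z$ is holomorphic in a root of $\sigma$, and its limit $F_\infty$ is a $\gamma_0$-invariant Lagrangian. The norm defined by $F_z$ is asymptotic to the $\gamma_0$-invariant norm defined by $e^{z\nu}F_\infty$.

For a flat real vector $x$, the Schwarz lemma gives
$$\bigl|d\log|x|^2\bigr|\le(1+o(1))\,|dz|/\operatorname{Im}z.$$
So the norm is within a factor $\ell^{O(1)}$ of a constant one, and the norms at $z$ and $z+a$ are asymptotic for fixed real $a$. Applied to $e^{z\nu}F_\infty$ in the real direction, the same inequality bounds $2|(\nu x,x)|/|x|^2$. Since $\nu^2=0$, this gives $\|\nu\|\le(2\pi+o(1))/\ell$.

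Choose a $\gamma_0$-invariant complement of $F_\infty$, with eigenvalues $e^{2\pi i\alpha_j}$, where $0\le\alpha_1\le\dots\le\alpha_g<1$. Project $V^\gamma_{\mathbb C}$ to this complement along $e^{-z\nu}F_z$. By equivariance, the coordinates of the projection in an eigenbasis have the form
$$x\mapsto\sigma^{\alpha_j}\beta_j(\sigma)(x),\qquad j=1,\dots,g,\tag{3.3.1}$$
where the functionals $\beta_j(\sigma)$ are holomorphic at $0$. The kernel of the projection is $F_z\cap V^\gamma_{\mathbb C}$.

**Lemma 3.3.2.** *Fix $a\in\mathbb R$, and let $K\subset V_z\oplus V_{z+a}$ be the diagonal copy of $V^\gamma$. Assume that $\dim(K\cap JK)\ge2(g-r-\rho)$ for all $z$, where $\rho\ge0$. Fix $0<s_0\le1$ and put $s=s_0/\ell$. Then*
$$\log{\det}'(\gamma-1)+\Theta_s(I)+\Theta_s(K)\le r\log\frac4{s_0}+\rho\log\frac2{s_0}+o(1).$$

*Proof.* The eigenvalues of $\gamma$ are $e^{\pm2\pi i\alpha_j}$. Let $u$ be the number of nonzero $\alpha_j$, and let $t$ be the rank of $\nu$ on $V^{\gamma_0}$. Then $r=t+2u$. The eigenspaces of $\gamma_0$ are asymptotically orthogonal, so
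$$\log{\det}'(\gamma-1)\le t\log\frac{2\pi}\ell+2\sum_{\alpha_j>0}\log(2\sin\pi\alpha_j)+o(1).$$

Consider the eigenvalues $\lambda_l$ of $K$. Restrict (3.3.1), at both $z$ and $z+a$, to the common kernel of the $\beta_j(0)$ with $j<l$. The minimax principle gives
$$\lambda_l\le|\sigma|^{2\alpha_l}\ell^{O(1)}\quad(l\le g),\qquad \lambda_l\le|\sigma|^2\ell^{O(1)}\quad(l>g).$$
By assumption, at most $g+\rho$ of the $\lambda_l$ are nonzero.

We have $\dim K=2(g-u)-t$. Thus, the eigenvalues with $l>g-u$ and their partners $1-\lambda_l$ account for all but $t$ eigenvalues. For these $t$, use $\eta_s\le2^{s-1}/s$. We obtain
$$\Theta_s(K)\le\frac t2\log\frac\ell{2s_0}-\sum_{\alpha_j>0}\log(1-e^{-2s_0\alpha_j})-\rho\log(1-e^{-2s_0})+o(1).$$

If $a=0$, the assumption holds with $\rho=0$, and $\Theta_s(K)=\Theta_s(V^\gamma)=\Theta_s(I)$. So $\Theta_s(I)$ satisfies the same bound with $\rho=0$. Add the three bounds and use $\pi<4$ and
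$$\sin\pi\alpha\le4\alpha(1-\alpha),\qquad 1-e^{-2s_0\alpha}\ge2s_0\alpha(1-\alpha),\qquad 1-e^{-2s_0}\ge s_0/2.\qquad∎$$

## 4. Coinvariants of the monodromy

This section proves the following statement, from which the principal results are derived.

**Theorem 4.0.1.** *Let $\Lambda$ be a family of rank $2g$ over a nonempty Zariski open subset $U\subset B$. Let $\Gamma=\pi_1(U)$ and $\dim V^\Gamma=2q$. Then the group of coinvariants is $\Lambda_\Gamma\cong\mathbb Z^{2q}\oplus T$, where $|T|\le c(d)^{2(g-q)}$.*

### 4.1. Reductions

By the theorem of the fixed part, $V^\Gamma$ and its orthogonal complement $V'$ define subfamilies. The torsion of $\Lambda_\Gamma$ is a quotient of $(\Lambda\cap V')_\Gamma$. Coinvariants are right exact, and families are semisimple up to isogeny. So we may assume that $\Lambda$ is simple and $V^\Gamma=0$.

Write $T=\Lambda_\Gamma=\Lambda/\Lambda_0$ and $|T|=N^{2g}$, with $N$ real. Scale $\Omega$ so that $\operatorname{vol}\Lambda_0=1$. Then $\Lambda_0$ and $\Lambda$ are semistable, of slopes $0$ and $-\log N$.

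Suppose that $h=0$. Then $\Gamma$ acts by isometries, and it acts trivially on $\Lambda/\Lambda_0$. A vector of $\Lambda$ in the open Voronoi cell of $\Lambda_0$ is therefore invariant, hence zero. Minkowski's theorem gives $N\le2$.

From now on, assume that $h>0$ and $N>4e^2$; note that $4e^2<30$. Choose $f\colon B\to\mathbb P^1$ of degree $d$. Shrink $U$ so that it is the full preimage of its image and $f$ is unramified on it. Choose a coordinate $w$ on $\mathbb P^1$ with $\infty\in f(U)$. At a puncture $v$, choose $\sigma$ so that $w-w(v)=\sigma^{m_v}$.

### 4.2. Gluing two fibers

The local system $\Lambda/\Lambda_0=T$ is constant. Hence, the lattices
$$\Pi_{b,b'}=\{(x,y)\in\Lambda_b\oplus\Lambda_{b'}: x\text{ and }y\text{ have the same image in }T\}$$
form a family over each component of $U\times_{\mathbb P^1}U$, including the diagonal. One has $\operatorname{vol}\Pi=N^{-2g}$. Let $W_j$, $\mu_j$, $n_j$ be the steps, slopes and ranks of the quotients in its canonical filtration.

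**Lemma 4.2.1.** *One has $\mu_j=\log(\sqrt2/N)+y_j\log(N/2)$, where $0\le y_j\le1$ and $\sum n_jy_j=2g$.*

*Proof.* Take a generic pair $(b,b')$ with $b,b'$ generic. Let $W$ be a rational complex subspace of dimension $n$. Let $p_1,p_2$ be its projections to $V_b,V_{b'}$, with kernels of dimensions $a_1,a_2$.

The kernel of $p_i$ on $\Pi\cap W$ lies in a copy of $\Lambda_0$, and its image lies in a copy of $\Lambda$. By semistability,
$$\operatorname{vol}(\Pi\cap W)\ge N^{-(n-a_i)}/{\det}'p_i.$$
Since $p_1^*p_1+p_2^*p_2=1$, one has $\det'p_1\det'p_2\le2^{-(n-a_1-a_2)}$. Multiplying the two inequalities and using $N\ge2$, we get $\operatorname{vol}(\Pi\cap W)\ge(\sqrt2/N)^n$. Thus $y_j\ge0$.

The dual lattice $\Pi^*$ lies in $\Lambda_0^*\oplus\Lambda_0^*$ and meets each summand in $\Lambda^*$. The same argument shows that its slopes are at least $\log\sqrt2$, which means that $y_j\le1$. The last identity restates $\sum n_j\mu_j=-2g\log N$. ∎

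Fix a puncture $v$ and a number $a\in\{0,1/m_v,\dots,(m_v-1)/m_v\}$. The points with coordinates $z$ and $z+a$ have the same image under $f$. Consider $\Pi$ over these pairs, and take $K$ as in Lemma 3.3.2. Both $K$ and the $W_j$ are flat, so the numbers $k_j$ of Proposition 3.2.1 do not depend on $z$. Put
$$\rho=\rho_{v,a}=\sum_jk_jy_j\ge0,\qquad R=\sum_{v,a}(r_v+\rho_{v,a}),$$
where $r_v$ is the number $r$ at $v$. We will bound the height from both sides in terms of $R$.

For $y\in(0,1)$, take in (3.2.2) the step formed by all $j$ with $y_j<y$. The average over $y$ of its distance to $K$ is
$$\sum_j\bigl((n_j-k_j)(1-y_j)+k_jy_j\bigr)=2g-(2g-r)+2\rho.$$
Since $W_i$ is complex, $\operatorname{dist}(K,JK)\le2\operatorname{dist}(K,W_i)$. Therefore,
$$\min_i\operatorname{dist}(K,W_i)\le r+2\rho,\qquad \dim(K\cap JK)\ge2(g-r-\rho).\tag{4.2.2}$$

### 4.3. A lower bound for the height

**Proposition 4.3.1.** *One has $NR/(4e^2)\le5dh$.*

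*Proof.* Fix $v,a$ as above. Since $(\gamma-1)\Lambda\subset\Lambda_0\cap I$, we have
$$\operatorname{vol}(\Lambda\cap V^\gamma)\operatorname{vol}(\Lambda_0\cap I)\le N^{-2g}\,{\det}'(\gamma-1).\tag{4.3.2}$$
The lattice $\Pi\cap K$ is the diagonal copy of $\Lambda\cap V^\gamma$, and the norms at $z$ and $z+a$ are asymptotic. So Lemma 4.2.1 gives
$$\log\operatorname{vol}(\Pi\cap K)-\sum k_j\mu_j=\log\operatorname{vol}(\Lambda\cap V^\gamma)+(2g-r)\log N-\rho\log\frac N2+o(1).$$

Let $s=s_0/\ell$. Apply Proposition 3.2.1 to $\Pi$ and $K$, and Proposition 2.2.2 to $e^{1/2}(\Lambda_0\cap I)$. All logarithms of covolumes are $O(\log\ell)$, so the factors $1-s$ can be dropped at the cost of $o(1)$. By (4.2.2), (4.3.2) and Lemma 3.3.2,
$$\begin{aligned}
s\bigl(\psi(\Pi)+\varphi(e^{1/2}\Lambda_0)\bigr)
&\le r+\rho-r\log N-\rho\log\tfrac N2\\
&\qquad+\log{\det}'(\gamma-1)+\Theta_s(I)+\Theta_s(K)+o(1)\\
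&\le(r+\rho)\log\frac{4e}{Ns_0}+o(1).
\end{aligned}$$
With $s_0=4e^2/N<1$, this becomes
$$\psi(\Pi)+\varphi(e^{1/2}\Lambda_0)\le\Bigl(-\frac{N(r+\rho)}{4e^2}+o(1)\Bigr)\ell.\tag{4.3.3}$$

Now define a function on $f(U)$ by
$$\Psi(w)=\sum_{b,b'\in f^{-1}(w)}\bigl(\psi(\Pi_{b,b'})+\varphi(e^{1/2}\Lambda_{0,b})\bigr).$$
All its terms are nonpositive. The term of $(b,b')$ has $dd^c\ge-3\omega(b)-2\omega(b')$, so $dd^c\Psi\ge-5d\,f_*\omega$.

Near $w(v)$, each value of $a$ corresponds to $m_v$ ordered pairs $(b,b')$, and $\ell=-m_v^{-1}\log|w-w(v)|$. The statement follows from (4.3.3) and Lemma 3.1.2. ∎

### 4.4. An upper bound for the height

The next statement refines the Arakelov inequality. Its proof replaces an almost invariant subspace with an invariant one; for results of this kind, see [KP].

**Proposition 4.4.1.** *One has $h\le R$.*

*Proof.* Let $\theta\colon F\to V_{\mathbb C}/F=F^*$ be the Kodaira–Spencer map in the direction $\partial/\partial w$. It is symmetric. Let $P$ be the quotient of $F$ by the subbundle generically equal to $\ker\theta$. Then $\det\theta$ is a nonzero holomorphic section of $(\det P)^{-2}$ over $U$.

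The curvature of $F$ vanishes on $\ker\theta$, so that subbundle has nonpositive curvature. Hence $c_1(P)\ge\omega$, and the Poincaré–Lelong formula gives
$$dd^c\log\|\det\theta\|\ge2\omega.\tag{4.4.2}$$

We estimate the growth of $\det\theta$ at a puncture $v$. By (3.3.1), the subspace $F'=F\cap V^\gamma_{\mathbb C}$ is defined over the field of meromorphic germs in $\sigma$. Its conjugates over the field of germs in $w$ are the subspaces $F'_a$ obtained by substituting $z+a$ for $z$. Let $\dim F'=g-p$. By (4.2.2), at a general point,
$$\dim_{\mathbb C}(F'\cap F'_a)=\tfrac12\dim(K\cap JK)\ge g-r_v-\rho_{v,a}.$$
So $\operatorname{dist}(F',F'_a)\le2(r_v+\rho_{v,a})-2p$.

The function $W\mapsto\sum_a\operatorname{dist}(W,F'_a)$ on subspaces over the field of germs is submodular and Galois invariant. Its minimizers are closed under sums, so the largest minimizer $F^0$ is Galois invariant. Comparing the values at $F^0$ and $F'$, we get
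$$m_v\operatorname{dist}(F,F^0)\le m_vp+\sum_a\operatorname{dist}(F',F'_a)\le2\sum_a(r_v+\rho_{v,a}).\tag{4.4.3}$$

Being invariant, $F^0$ defines a holomorphic map from a disk in the $w$-line to a Grassmannian. Its derivative in $w$ is therefore bounded in a constant norm. So the restriction of $\theta$ to $F\cap F^0$, taken modulo $F+F^0$, has norm $\ell^{O(1)}$. It follows that all but $\operatorname{dist}(F,F^0)$ singular values of $\theta$ are at most $\ell^{O(1)}$. The others are $O(|\sigma|^{-m_v})$ by the Schwarz lemma. Thus
$$\log\|\det\theta\|\le\bigl(m_v\operatorname{dist}(F,F^0)+o(1)\bigr)\ell.$$
By (4.4.2), Lemma 3.1.2 and (4.4.3),
$$2h\le\sum_vm_v\operatorname{dist}(F,F^0)\le2R.\qquad∎\tag{4.4.4}$$

### 4.5. Proof of Theorem 4.0.1

Since $h>0$, Propositions 4.3.1 and 4.4.1 give $N\le20e^2d<150d$.

If $d=1$, use instead the function
$$\Psi=\varphi(e^{1/2}N^{-1}\Lambda^*)+\varphi(e^{1/2}\Lambda_0).$$
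It is generically finite by Proposition 2.4.2, and $dd^c\Psi\ge-2\omega$. Apply Proposition 2.2.2 to the intersections of both lattices with $I$. By (2.2.1), (4.3.2) and Lemma 3.3.2 with $a=\rho=0$, we get
$$s\Psi\le r\log\frac{4e}{Ns_0}+o(1).$$
As before, this yields $N\sum r_v/(4e^2)\le2h$.

On the other hand, one may now take $F^0=F'$ in the first inequality of (4.4.4). Since $\operatorname{dist}(F,F')\le r_v$, we have $2h\le\sum r_v$. Hence $N\le4e^2<30$. ∎

## 5. Applications

We deduce the statements of Subsection 1.2 and give examples showing how far they can be improved.

### 5.1. Proof of Theorem 1.2.1 and Corollary 1.2.2

Over a suitable $U\subset B$, the surface $Y$ is a smooth family of curves $Y_b$ of genus $g$. Let $\Lambda_b=H_1(Y_b)$. By the Leray spectral sequence and the invariant cycle theorem, $\dim V^\Gamma=2q$.

Let $Y^\circ\to U$ be the unramified double covering obtained by removing the preimage of $C\cup E$. The dihedral covering gives a homomorphism $H_1(Y^\circ)\to\mathcal Q$. Its composition with $H_1(Y_b^\circ)\to H_1(Y^\circ)$ is onto and monodromy invariant.

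A loop about a puncture of $Y_b^\circ$ maps either to the square of a reflection, which is trivial, or into $\mathcal R$. Hence $\mathcal Q/\mathcal R$ is a quotient of $\Lambda_\Gamma$, and Theorem 1.2.1 follows from Theorem 4.0.1.

Now let $C$ be irreducible and $n$ odd. The meridians of $C$ are conjugate and generate the group of a fiber, so the covering is uniform and $\mathcal R=0$. The permutation module $\mathbb F_2^n$ on the points of $C$ in a fiber splits as $\mathbb F_2\oplus\Lambda/2\Lambda$. The action is transitive, so the coinvariants of this module have dimension one. Hence $\Lambda_\Gamma\otimes\mathbb F_2=0$, and $q=0$. For a plane curve, blow up the given point and take for $E$ the exceptional divisor. ∎

### 5.2. Proof of Theorem 1.2.3

Let $\Lambda$ be the family of the dual abelian variety. Since the trace is trivial, $V^\Gamma=0$. The Weil pairing identifies $A(\mathbb C(B))_{\rm tors}$ with $\operatorname{Hom}(\Lambda_\Gamma,\mathbb Q/\mathbb Z)$. Apply Theorem 4.0.1. ∎

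### 5.3. Examples

Neither $\mathcal R$ nor $\mathbb Z^{2q}$ can be left out of Theorem 1.2.1. The curve $y^2=x^k$ has a $\mathbb D(\mathbb Z_k)$-covering for every $k$, and the trivial trigonal curves of [D1] have $\mathbb D(\mathbb Z^2)$-coverings.

Exponential growth in $n$ is unavoidable. For odd $n$, the union of $n$ general lines has a uniform covering with group $\mathbb Z_2^n=\mathbb D(\mathbb Z_2^{n-1})$. Here $q=0$, since the monodromy contains the squares of the transvections along a chain of cycles spanning $H_1(Y_b)$.

Finally, let $N=\max(5,\lceil d^{1/3}\rceil)$. The modular curve $X(N)$ has gonality at most $d$: it is rational for $N=5$, and otherwise its degree over the $j$-line is at most $N^3/2\le(N-1)^3\le d$. On the universal elliptic curve over $X(N)$, multiplication by $N$ followed by the quotient by $\pm1$ is a uniform $\mathbb D(\mathbb Z_N^2)$-covering of a trigonal curve. The $g$-th power of this elliptic curve has $N^{2g}$ rational torsion points. This gives the lower bound stated after Theorem 1.2.3.
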